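\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label={\upshape(\arabic*)},leftmargin=*}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\FF}{\mathbf F}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\bx}{\mathbf x}
\newcommand{\OO}{\mathcal O}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\disc}{disc}

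\title{Integral points on affine cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a general cubic polynomial in four variables with integer
coefficients, whose cubic part has a nontrivial rational zero. We prove
that $f=0$ is soluble in integers, provided that a real condition and
finitely many $p$-adic conditions hold on one hyperplane tangent at
infinity. We also show that the integer solutions are then Zariski dense
and are not thin. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Davenport and Lewis \cite{DL64} studied the solubility in integers of a
cubic equation
\[
f(x_1,\ldots,x_n)=0
\]
which need not be homogeneous. When the cubic part is nonsingular and
there is no congruence obstruction, the usual counting heuristic predicts
many solutions as soon as $n\ge4$.

Let $f=F+G\in\ZZ[x_1,\ldots,x_4]$, where $F$ is a cubic form and
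$\deg G\le2$. We consider the affine cubic threefold
\begin{equation}\label{eq:U}
U:\quad f(\bx)=0\ \subset\Aff^4_\QQ
\end{equation}
and its closure $X\subset\PP^4_\QQ$. The boundary is the cubic surface
\begin{equation}\label{eq:D}
D:\quad F(\bx)=0\ \subset\PP^3_\QQ .
\end{equation}

For polynomials with nonsingular cubic part, Browning and Heath-Brown
\cite{BHB09} proved the integral Hasse principle in ten or more variables.
In three variables it can fail, as Ghosh and Sarnak \cite{GS22} showed for
Markoff surfaces. Special equations in three or four variables have been
solved by explicit constructions, for instance by Dem'janenko \cite{Dem66}
for sums of four cubes and by Koll\'ar and Li \cite{KL24} for Mordell's
surfaces. Hassett and Tschinkel \cite{HT08} proved density theorems for
integral points on log Fano varieties over function fields. Corvaja and
Zucconi \cite{CZu22} obtained density on certain log Fano threefolds over
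number fields, and Coccia \cite{Coc19} obtained the Hilbert property for
affine cubic surfaces, in both cases after enlarging the ground ring. Over
$\ZZ$ itself, the integral points of a smooth affine cubic surface can be
dense and yet thin \cite{CZ26}. For the family \eqref{eq:U}, we prove both
the existence of integral points and the Hilbert property over $\ZZ$,
starting from a rational point of $D$. By work of Browning and Zanoli
\cite{BZ26}, more than $99.99\%$ of cubic surfaces have such a point.

Let $P\ne0$ be a zero of $F$, and let $G_2$ be the quadratic part of $G$.
Then
\[
f(\bx+tP)=\ell_P(\bx)\,t^2+\bigl(P\cdot\nabla f(\bx)\bigr)t+f(\bx),
\qquad \ell_P(\bx)=\nabla F(P)\cdot\bx+G_2(P).
\]
The hyperplane $H_P=\{\ell_P=0\}$ is tangent to $X$ at $P$. In coordinates
\begin{equation}\label{eq:coordinates}
\bx=\mathbf e_0+u\mathbf e_1+v\mathbf e_2+tP
\end{equation}
on $H_P$, the \emph{tangent section} $Y_P=U\cap H_P$ has the equation
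\begin{equation}\label{eq:Y}
t\,q(u,v)+c(u,v)=0,\qquad \deg q\le2,\quad\deg c\le3.
\end{equation}
The solutions of $q=c=0$ correspond to the lines on $U$ with direction $P$.

We call $f$ \emph{general} if $X$ and $D$ are smooth and, at the generic
point $P$ of $D$, the conic $q=0$ is smooth and $q=c=0$ consists of six
points whose Galois group over $\QQ(D)$ contains $A_6$. For every
nonsingular $F$, this holds for all $G$ outside a proper Zariski closed
subset (Lemma~\ref{lem:general}). A prime $p$ is \emph{bad} if $p\le7$, or
if $X$ or $D$ is singular modulo $p$. The set $D(\RR)$ has at most two
components, and we write $D(\RR)^0$ for the one containing the real lines.

Our main result is the following local-to-global statement, proved in
Section~\ref{sec:threefold}.

\begin{thm}\label{thm:main}
Let $f$ be general and let $P\in D(\QQ)\cap D(\RR)^0$. Suppose that, for
each bad prime $p$, the surface $Y_P$ has a smooth $\QQ_p$-point lying in
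$\ZZ_p^4$. Then $f=0$ is soluble in integers. The integer solutions are
Zariski dense in $U$ and do not form a thin set.
\end{thm}

The solutions also satisfy a form of strong approximation.

\begin{thm}\label{thm:approximation}
Under the hypotheses of Theorem~\ref{thm:main}, there is a polynomial
$g\in\ZZ[\bx]$, not identically zero on $U$, with the following property.
For every $n\ge1$, each solution of $f(\bx)\equiv0\pmod n$ with
$\gcd(g(\bx),n)=1$ is the reduction of an integer solution of $f=0$.
\end{thm}

For suitable cubic parts, the local conditions hold whatever the terms of
lower degree may be.

\begin{thm}\label{thm:leading}
Let
\[
F=x_1^2x_2+x_1Q(x_2,x_3,x_4)+C(x_2,x_3,x_4)
\]
be a nonsingular integral cubic form such that $Q(0,x_3,x_4)$ is primitive,
with positive odd discriminant. Then every general $f$ with cubic part $F$
has a Zariski dense, non-thin set of integer zeros.
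\end{thm}

If a fixed denominator is allowed, a rational point at infinity is the only
arithmetic hypothesis needed.

\begin{thm}\label{thm:denominators}
Let $f$ be general and suppose $D(\QQ)\ne\varnothing$. Then there is an
integer $N\ge1$, divisible only by bad primes, such that the zeros of $f$
in $N^{-1}\ZZ^4$ are Zariski dense in $U$ and are not thin.
\end{thm}

These results do not give the integral Hasse principle in full. They
require a rational point on $D$, and at a bad prime our hypothesis can be
stronger than $p$-adic solubility; see Remark~\ref{rmk:limits}.

To solve \eqref{eq:Y}, one must make $q$ divide $c$. We arrange that $q$ is
a fixed multiple of a product $p_1p_2$ of two primes, and then move along
the conic $q=\mathrm{const}$ by a unit of a real quadratic field until
$p_1p_2$ divides $c$. The unit has to be close to a primitive root modulo
both primes. Cooke and Weinberger \cite{CW75} used units in a similar way,
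under the generalised Riemann hypothesis, to construct division chains. We
avoid that hypothesis by varying $P$, and with it the quadratic field, so
that the method of Gupta and Murty \cite{GM84} and Heath-Brown \cite{HB86}
applies. Cohen \cite{Coh06} applied their method earlier to units in
several quadratic fields. The required values of $q$ are found by Linnik's
dispersion method \cite{Lin63}.

Section~\ref{sec:geometry} constructs many tangent sections with the same
local behaviour, and Section~\ref{sec:primes} contains the analytic
estimates. In Section~\ref{sec:surfaces} we show that one of these sections
has an integral point. Section~\ref{sec:threefold} returns to the
threefold, and Section~\ref{sec:consequences} deduces
Theorems~\ref{thm:leading} and~\ref{thm:denominators}.

\subsection*{Notation and conventions}
Thin sets are understood as in \cite[Chapter~3]{Ser08}. For a quadratic
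field $K$, we denote conjugation by a bar and the norm by $\Nm$, and put
$\OO_p=\OO_K\otimes\ZZ_p$. We write $\ee(s)=\exp(2\pi is)$. A starred sum
runs over primitive characters or over reduced residues. In
Sections~\ref{sec:primes} and~\ref{sec:surfaces} the letter $\ell$ denotes
a prime, and implied constants are absolute unless we say otherwise. The
phrase ``$x$ is large'' allows a threshold depending on all the other data.

\section{Geometry and local points}\label{sec:geometry}

\subsection{The tangent sections}

Let $\Delta$ be the discriminant of the quadratic part of $q$. That
quadratic part is the second fundamental form of $D$ at $P$, up to a
scalar, so $\Delta$ is well defined up to nonzero squares. The point $P$ is
\emph{parabolic} if $\Delta=0$. A real point is \emph{hyperbolic} if
$\Delta>0$.

\begin{lem}\label{lem:parabolic}
Suppose that $D$ is smooth. Then $D(\RR)^0$ contains hyperbolic points, and
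$\Delta$ is not a square in $\overline\QQ(D)$.
\end{lem}

\begin{proof}
The conics residual to a line of $D$ cut out on it a base-point-free pencil
of degree two. Its two ramification points are the only parabolic points on
the line. Any other real point of a real line is hyperbolic, because the
line gives a real isotropic direction.

The parabolic points form the curve cut out by the Hessian of $F$, and we
have just seen that this curve contains no line. At a general point of any
of its components, the tangent plane therefore cuts out a cuspidal cubic.
Near such a point, $D$ is the graph of a function $h(u,v)$ with quadratic
part $u^2$ and a nonzero coefficient of $v^3$. Then
$h_{uu}h_{vv}-h_{uv}^2$ has nonzero differential, so $\Delta$ has odd order
along the component.
\end{proof}

\begin{lem}\label{lem:general}
Let $F$ be nonsingular. Then $F+G$ is general for all $G$ in a nonempty
Zariski open subset of the space $\Aff^{15}$ of quadratic polynomials.
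\end{lem}

\begin{proof}
The threefold $X$ is smooth along $D$, and is smooth everywhere for all but
finitely many values of the constant term of $G$. Fix a nonparabolic point
$P\in D(\CC)$ lying on no line of $D$. As $G$ varies, $q$ and $c$ run
through all polynomials with given coprime leading forms, and we may take
the leading form of $q$ to be $uv$. For $q=uv-1$, the conic is smooth and
$u^3c(u,u^{-1})$ is an arbitrary sextic with prescribed nonzero extreme
coefficients. Hence the cover $q=c=0$ of $\Aff^{15}\times D$ has geometric
monodromy group $S_6$.

The monodromy group over the geometric generic fibre of
$\Aff^{15}\times D\to\Aff^{15}$ is a normal subgroup of $S_6$. It is
transitive, since the cover is birational to the Fano surface of lines on
$X$, which is irreducible \cite{CG72}. It therefore contains $A_6$, and the
same holds over a dense open subset of $\Aff^{15}$.
\end{proof}

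From now on, $f$ is general.

\begin{lem}\label{lem:local}
If $p$ is not bad and $P\in D(\QQ_p)$, then $Y_P$ has a smooth point in
$\ZZ_p^4$.
\end{lem}

\begin{proof}
Since $D$ is smooth modulo $p$, the coordinates \eqref{eq:coordinates} can
be chosen over $\ZZ_p$. If $q\not\equiv0\pmod p$, then $q$ takes a unit
value and we solve \eqref{eq:Y} for $t$. Otherwise the reduction of the
hyperplane section is the cone over the plane cubic $c=0$. A hyperplane
section of a smooth cubic threefold has only finitely many singular points,
so this plane cubic is smooth. It has at least $p+1-2\sqrt p>3$ points over
$\FF_p$. One of them is affine, and Hensel's lemma applies.
\end{proof}

\subsection{Rational points on the boundary}

If the line through $A,B\in D$ meets $D$ in three distinct points, we call
the pair \emph{transversal} and denote the third point by $A\circ B$. The
birational involution $\sigma_A:B\mapsto A\circ B$ is a local isomorphism
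at each such $B$. Suppose that $D(\QQ)\ne\varnothing$. By the theorem of
Segre (see \cite{Kol02}), there is a dominant rational map
$\Phi:\Aff^2\dashrightarrow D$ over $\QQ$. The next two lemmas use
arguments of the kind found in \cite{SD01} and \cite{CZ17}.

\begin{lem}\label{lem:open}
For a finite set $S$ of primes, the closure of $D(\QQ)$ in
$D(\RR)\times\prod_{p\in S}D(\QQ_p)$ is open. In particular, a point of
$D(\QQ)\cap D(\RR)^0$ can be approximated at $S$ by hyperbolic rational
points.
\end{lem}

\begin{proof}
Let $\Omega$ be the closure. By weak approximation on $\Aff^2$, it contains
a nonempty open set $\Omega_0$. By continuity, it is stable under $\circ$
for pairs which are transversal at every place. Given $A\in\Omega$, choose
$B\in\Omega_0$ transversal to $A$. Then $A\circ B\in\Omega$, and
$\sigma_{A\circ B}$ maps a small neighbourhood of $B$ onto a neighbourhood
of $A$ contained in $\Omega$. Thus $\Omega$ is open and closed. If it
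contains a point with real component in $D(\RR)^0$, we may replace that
component by any other point of $D(\RR)^0$. Now use
Lemma~\ref{lem:parabolic}.
\end{proof}

\begin{lem}\label{lem:parametrization}
Let $P\in D(\QQ)$ and let $E/\QQ(D)$ be a finite Galois extension. There is
a dominant map $\Psi:\Aff^2\dashrightarrow D$ over $\QQ$, defined at $0$
and with $\Psi(0)=P$, for which $\QQ(\Aff^2)$ and $E\overline\QQ$ are
linearly disjoint over $\QQ(D)$.
\end{lem}

\begin{proof}
Choose a point $B_i$ on each geometric component of the branch curve of $E$
in $D$. For $A$ in a dense open subset of $D$, every pair $(A,B_i)$ is
transversal and $A\circ B_i$ lies outside the branch curve of $\Phi$. Take
$A=P\circ\Phi(z_0)$ with $z_0\in\QQ^2$ general, and put
$\Psi(z)=\sigma_A(\Phi(z_0+z))$. Then $\Psi(0)=P$, and the extension
defined by $\Psi$ is unramified along every branch component of $E$.

Consequently $\QQ(\Aff^2)\cap E\overline\QQ$ is unramified along all curves
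of $D$, and is regular over $\QQ$. Since $D_{\overline\QQ}$ is simply
connected, purity shows that this intersection is $\QQ(D)$. As
$E\overline\QQ/\QQ(D)$ is Galois, the two fields are linearly disjoint.
\end{proof}

\begin{defn}\label{def:admissible}
A surface $Y$ of the form \eqref{eq:Y} over $\QQ$ is \emph{admissible} if
$\Delta$ is positive and not a square, the conic $q=0$ is smooth, and
$q=c=0$ consists of six points whose Galois group contains $A_6$.
\end{defn}

Such a surface is smooth, since the six intersections are transversal. Put
$K=\QQ(\sqrt\Delta)$ and let $\theta$ be one of the six points. The Galois
group over $K$ still contains $A_6$, which acts primitively. Hence the
maximal abelian subfields of $\QQ(\theta)$ and $K(\theta)$ are $\QQ$ and
$K$, respectively. If $q=au^2+buv+\cdots$ has centre $(u_0,v_0)$, then
\begin{equation}\label{eq:norm}
\kappa q=\Nm(\xi)-\alpha,\qquad
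\xi=2a(u-u_0)+(b+\sqrt\Delta)(v-v_0),
\end{equation}
where $\kappa=4a$ and $\alpha=-4a\,q(u_0,v_0)$ are nonzero.

A prime is \emph{exceptional} for $Y$ if it equals $2$, ramifies in
$K(\theta)$, divides the denominator of a coefficient of $q$ or $c$, or
divides the numerator or denominator of $\kappa$, $\alpha$ or $\Delta$. At
every other prime, $\xi$ identifies $\ZZ_p^2$ with $\OO_p$.

\begin{prop}\label{prop:many}
Let $P\in D(\QQ)$ be hyperbolic, let $S$ be a finite set of primes, and let
$W$ be a neighbourhood of $P$ in $\prod_{p\in S}D(\QQ_p)$. For every large
$J$ there are $P_1,\ldots,P_J\in D(\QQ)\cap W$, with coordinates
\eqref{eq:coordinates}, such that:
\begin{enumerate}
\item the surfaces $Y_{P_j}$ are admissible, with distinct fields $K_j$;
\item for each $j$, only $O_{f,P,W}(\log J)$ primes are exceptional for
$Y_{P_j}$ or divide a denominator in \eqref{eq:coordinates}.
\end{enumerate}
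\end{prop}

\begin{proof}
Choose \eqref{eq:coordinates} over $\QQ(D)$. Apply
Lemma~\ref{lem:parametrization} to the field generated by $\sqrt\Delta$ and
the six points. After pulling back by $\Psi$, the Galois group $\Gamma$ of
the six points still contains $A_6$, and $\Delta$ is not a square in
$\overline\QQ(\Aff^2)$.

Hilbert's irreducibility theorem, in its form compatible with weak
approximation \cite[\S3.5]{Ser08}, gives $z^*\in\QQ^2$ close to $0$ at $S$
and at the real place, where the coordinates specialize, the conic is
smooth and the Galois group is $\Gamma$. Add to $S$ finitely many primes
whose Frobenius elements meet all conjugacy classes of $\Gamma$. No proper
subgroup meets all these classes. Thus every rational $z$ close enough to
$z^*$ at $S$ and at the real place has the same properties, and $\Psi(z)$
is a hyperbolic point of $W$.

The function $\Delta$ remains a nonsquare over $\overline\QQ$ on a general
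line $z^*+sw$ through $z^*$. Put $s=N/(1+Nk)$, where $N$ is a high power of
$\prod_{p\in S}p$. Every large integer $k$ then gives a point close enough
to $z^*$. Modulo squares in $\QQ(k)$, write $\Delta=d(k)$ with
$d\in\ZZ[k]$ separable and nonconstant.

We count the fields $\QQ(\sqrt{d(k)})$ by their ramified primes, as in
\cite{DZ94}. There are $\gg T/\log T$ large primes $p\le T$ modulo which $d$
has a simple root. Each of them divides $d(k)$ exactly once for some
$k\in[p,3p]$. Each such value $d(k)$ has $O(\log T)$ prime factors, so we
obtain $\gg T/(\log T)^2$ distinct quadratic fields. Taking $T=J^2$ proves
(1). The primes in (2) divide the numerators or denominators of the values
at $k$ of finitely many fixed nonzero rational functions. Since
$k\le3J^2$, this proves (2).
\end{proof}

\section{Primes and shifted products}\label{sec:primes}

\subsection{Sifted primes}

We use the following theorem of Murty and Murty \cite{MM87}; see also
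\cite{MP13}. Let $L'/\QQ$ be Galois with group $\Gamma$, and let $C$ be a
conjugacy class which meets an abelian subgroup of index at most $i$, where
$i\ge4$. Let $\pi_C(x;d,a)$ count the primes $p\le x$ with Frobenius class
$C$ and $p\equiv a\pmod d$. For $\vartheta<1/(i-2)$ and every $A>0$,
\begin{equation}\label{eq:MM}
\sum_{\substack{d\le x^\vartheta\\(d,\disc L')=1}}\max_{(a,d)=1}
\left|\pi_C(x;d,a)-\frac{|C|}{|\Gamma|}\frac{\pi(x)}{\varphi(d)}\right|
\ll_{L',\vartheta,A}\frac{x}{(\log x)^A}.
\end{equation}

Let $0<\delta\le1/8$ be an absolute constant, to be fixed in
Lemma~\ref{lem:sieve}. Let $\mathcal P(x)$ be the set of primes
$p\in(x,2x]$ such that $p\equiv3\pmod4$ and $p-1$ has no odd prime factor
$\ell\le x^\delta$. An upper bound sieve gives
\begin{equation}\label{eq:upper}
|\mathcal P(x)|\ll x/(\log x)^2.
\end{equation}

Let $L$ be a number field of degree $12$ whose maximal abelian subfield is
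a quadratic field $K$, with character $\chi$. Let $M$ be divisible by $4$,
by $\disc K$ and by all primes ramified in $L$. We call
$a\in(\ZZ/M)^\times$ \emph{allowed} if
\[
\chi(a)=1,\qquad a\equiv3\pmod4,\qquad
a\not\equiv1\pmod\ell\quad\text{for all odd }\ell\mid M.
\]

\begin{lem}\label{lem:sieve}
There are absolute constants $\delta,c_1>0$ with the following property. If
$a$ is allowed and $x$ is large, then at least
\[
\frac{2c_1x}{\varphi(M)(\log x)^2}
\]
primes $p\in\mathcal P(x)$ satisfy $p\equiv a\pmod M$ and have a place of
degree one in $L$.
\end{lem}

\begin{proof}
Let $\widetilde L$ be the Galois closure of $L$ and put
$L'=\widetilde L(\zeta_M)$. Since $L\cap\QQ(\zeta_M)=K$ and $\chi(a)=1$,
some $\sigma\in\Gal(L'/L)$ sends $\zeta_M$ to $\zeta_M^a$. Its conjugacy
class $C$ has density at least $1/(12!\,\varphi(M))$. The subgroup
$\Gal(L'/\widetilde L)$ is central, so together with $\sigma$ it generates
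an abelian subgroup of index at most $12!$. Hence \eqref{eq:MM} holds with
$\vartheta=1/12!$, independently of $L$ and $M$, for moduli prime to $M$.

Sift the numbers $p-1$, where $p\in(x,2x]$ has Frobenius class $C$, by the
primes $\ell\le x^\delta$ not dividing $M$. The density function is
$1/\varphi(d)$. If $\delta$ is small enough in terms of $\vartheta$, the
fundamental lemma \cite[Chapter~6]{IK04} leaves a proportion
$\gg1/\log x$ of these primes.
\end{proof}

\subsection{Units in distinct quadratic fields}

Let $K_1,\ldots,K_J$ be distinct real quadratic fields, and let
$\epsilon_j\in\OO_{K_j}^\times$ have norm one and infinite order. Let
$\mathcal E_j(x)$ be the set of $p\in\mathcal P(x)$ which split in $K_j$
and for which the order of $\epsilon_j$ modulo a prime above $p$ is not
divisible by $(p-1)/2$. The choice of that prime is immaterial, as
$\overline{\epsilon_j}=\epsilon_j^{-1}$.

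\begin{lem}\label{lem:units}
If $x$ is large, then $\sum_{j=1}^J|\mathcal E_j(x)|\ll x/(\log x)^2$.
\end{lem}

\begin{proof}
We follow \cite{GM84}. The Galois group of $K_1\cdots K_J$ acts on the
$\epsilon_j$ through distinct characters, so these units are
multiplicatively independent. Put $r=\lceil2/\delta\rceil$. By
\eqref{eq:upper}, the primes lying in at most $r^2$ of the sets
$\mathcal E_j(x)$ make an acceptable contribution.

Suppose that $p$ lies in more than $r^2$ of them, and fix a prime
$\mathfrak p$ of the compositum above $p$. The number $(p-1)/2$ has at most
$r$ prime factors. Hence there are a prime $\ell>x^\delta$ dividing $p-1$
and $r$ of the units whose reductions modulo $\mathfrak p$ are $\ell$th
powers in $\FF_p^\times$. These generate a group of order at most
$2x^{1-\delta}$. It follows that $\mathfrak p$ divides
$\prod\epsilon_j^{n_j}-1$, where the product is over those $r$ units and
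the exponents, not all zero, satisfy $|n_j|\le H=(2x^{1-\delta})^{1/r}$.
With constants depending on the units, there are $O(H^r)$ such elements,
and each has a nonzero norm with $O(H)$ prime factors. The number of these
primes $p$ is therefore $O(H^{r+1})=O(x^{1-\delta/2})$, which is
negligible.
\end{proof}

\subsection{Norms among shifted products}

Let $M$ be divisible by all primes up to $J$, and suppose that
$\rho=M/\varphi(M)\le J^{1/5}$. Let $\chi$ be a real nonprincipal character
modulo $M$. Let $k,h,n_0$ be positive integers whose prime factors divide
$M$. Put $y=x^{\delta/2}$, and let $A\subset\mathcal P(x)$ and
$B\subset\mathcal P(y)$ each lie in a single class modulo $M$, with
\begin{equation}\label{eq:dense}
|A|\ge\frac{c_1x}{\varphi(M)(\log x)^2},\qquad
|B|\ge\frac{c_1y}{\varphi(M)(\log y)^2}.
\end{equation}
Assume that, for all $a\in A$ and $b\in B$,
\begin{equation}\label{eq:shift}
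kab+h=n_0n\qquad\text{with } n\in\ZZ \text{ and }\chi(n)=1.
\end{equation}

\begin{prop}\label{prop:shifted}
If $J$ exceeds an absolute constant and $x$ is large in terms of
$M,k,h,n_0$, then $\sum_{d\mid n}\chi(d)>0$ for some pair
$(a,b)\in A\times B$.
\end{prop}

Fix a smooth function $V$ on $(0,\infty)$ with $V(s)+V(1/s)=1$ and $V(s)=0$
for $s\ge2$. Pairing $d$ with $n/d$ gives
\begin{equation}\label{eq:hyperbola}
\sum_{d\mid n}\chi(d)=2\sum_{d\mid\nu}\chi(d)\,V\bigl(d\sqrt{n_0/\nu}\bigr),
\qquad\nu=kab+h.
\end{equation}
Put $R=y^{1/4}$. We treat the divisors below and above $R$ in two lemmas.
For much finer estimates of a similar kind, see \cite{Dra17}.

\begin{lem}\label{lem:small}
If $J$ exceeds an absolute constant and $x$ is large, then
\[
\sum_{a\in A}\sum_{b\in B}\ \sum_{d\mid kab+h,\ d\le R}\chi(d)
\gg L(1,\chi)\,|A||B|.
\]
\end{lem}

\begin{proof}
Write $A(\psi)=\sum_{a\in A}\psi(a)$. We first show that, for
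$2\le Z\le2R$,
\begin{equation}\label{eq:large-sieve}
\sum_{\substack{m\le Z\\(m,M)=1}}\ \sideset{}{^*}\sum_{\psi\bmod m}|A(\psi)|^2
\ll\rho^2(\log Z)^2|A|^2 .
\end{equation}
Write the elements of $A$ as $a_0+Mu$, and put
$\mathcal S(\beta)=\sum_u\ee(u\beta)$. By the usual Gauss sum argument, the
inner sum in \eqref{eq:large-sieve} is at most
$\sum^*_{i\bmod m}|\mathcal S(i/m)|^2$. The integers $u$ avoid two classes
modulo each prime $\ell\le x^\delta$ not dividing $M$. Let $\Pi$ be the
product of $M$ and the primes up to $Z$. For squarefree $d\le x^\delta$
prime to $\Pi$, Montgomery's inequality \cite{Mon68} gives
\[
\sideset{}{^*}\sum_{j\bmod d}
\Bigl|\mathcal S\Bigl(\frac im+\frac jd\Bigr)\Bigr|^2
\ge\Bigl|\mathcal S\Bigl(\frac im\Bigr)\Bigr|^2
\prod_{\ell\mid d}\frac2{\ell-2}.
\]
The sum of the last product over these $d$ is at least
\[
\Bigl(\sum_{l\le x^{\delta/2},\ (l,\Pi)=1}\frac1l\Bigr)^2
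\gg\Bigl(\frac{\varphi(\Pi)}{\Pi}\log x\Bigr)^2
\gg\frac{(\log x)^2}{\rho^2(\log Z)^2}.
\]
The fractions $i/m+j/d$ are distinct modulo $1$ and have denominators at
most $2x^{3/8}$. The large sieve therefore bounds the sum of
$|\mathcal S|^2$ over all of them by $O(x|A|/M)$. Together with
\eqref{eq:dense}, this proves \eqref{eq:large-sieve}. The same proof
applies to $B$, with $y$ in place of $x$. By Cauchy's inequality, for
$1\le Z\le R$,
\begin{equation}\label{eq:dyadic}
\sum_{\substack{Z\le m<2Z\\(m,M)=1}}\frac1{\varphi(m)}
\sideset{}{^*}\sum_{\psi\bmod m}|A(\psi)B(\psi)|
\ll\frac{\rho^2(\log2Z)^3}{Z}\,|A||B|.
\end{equation}

The elements of $A$ and $B$ are primes larger than $R$. Detecting the
condition $d\mid kab+h$ by characters, we find that the sum in the lemma is
\[
\sum_{\substack{m\le R\\(m,M)=1}}w(m)\sideset{}{^*}\sum_{\psi\bmod m}
\psi(k)\overline{\psi(-h)}A(\psi)B(\psi),\qquad
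w(m)=\sum_{d\le R,\ m\mid d}\frac{\chi(d)}{\varphi(d)}.
\]
Use the identity
\[
\frac{\varphi(m)}{\varphi(mn)}
=\frac1n\sum_{l\mid n,\ (l,m)=1}\frac{\mu^2(l)}{\varphi(l)}
\]
and the estimate $\sum_{n\le s}\chi(n)/n=L(1,\chi)+O_M(s^{-1/2})$, valid
for all $s>0$. They give
\[
w(m)=\frac{\chi(m)}{\varphi(m)}
\Bigl(L(1,\chi)\prod_{\ell\nmid m}\Bigl(1+\frac{\chi(\ell)}{\ell(\ell-1)}\Bigr)
+O_M\bigl((m/R)^{1/2}\bigr)\Bigr).
\]
The product lies between two absolute positive constants. By
\eqref{eq:dyadic}, the error terms contribute $O_M(R^{-1/2}|A||B|)$. The
main term for $m=1$ is $\gg L(1,\chi)|A||B|$. Every other $m$ exceeds $J$,
so the remaining main terms contribute
$O(\rho^2J^{-1/2}L(1,\chi)|A||B|)$. Since $\rho^2J^{-1/2}\le J^{-1/10}$,
the lemma follows.
\end{proof}

\begin{lem}\label{lem:large}
For $Z\ge R$ and $\varepsilon>0$, the sum
\[
E_Z=\sum_{a\in A}\sum_{b\in B}\Lambda(kab+h),\qquad
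\Lambda(\nu)=\sum_{d\mid\nu,\ Z<d\le2Z}\chi(d)V\bigl(d\sqrt{n_0/\nu}\bigr),
\]
is $O(x^{1+\varepsilon}yR^{-1/2})$. Here and in the proof, implied
constants may depend on $M,k,h,n_0$ and $\varepsilon$.
\end{lem}

\begin{proof}
The sum is empty unless $Z\ll\sqrt{xy}$. Let $w\ge0$ be smooth, supported
in $[1/2,3]$ and equal to $1$ on $[1,2]$. By Cauchy's inequality,
\begin{equation}\label{eq:cauchy}
E_Z^2\le x\sum_{b_1,b_2\in B}\mathcal T(b_1,b_2),\qquad
\mathcal T(b_1,b_2)=\sum_{a\in\ZZ}w(a/x)\Lambda(kab_1+h)\Lambda(kab_2+h).
\end{equation}
The divisor bound gives $\mathcal T(b,b)\ll x^{1+\varepsilon}$.

Suppose $b_1\ne b_2$, and fix the divisor $d_1$ of $kab_1+h$. It is prime to
$Mb_1$, and it confines $a$ to one class modulo $d_1$. Hence $\nu=kab_2+h$
runs through a class $\nu_1$ modulo $Q=kb_2d_1\asymp yZ$. We have
$(\nu_1,b_2)=1$ and $b_1\nu_1\equiv h(b_1-b_2)\pmod{d_1}$. In particular,
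$(\nu_1,Q)\ll y$. The contribution of $d_1$ is
\[
\chi(d_1)\sum_{Z<d\le2Z}\chi(d)\sum_{dl\equiv\nu_1\ (\mathrm{mod}\ Q)}W(d,dl).
\]
Here $W(d,\nu)$, the product of the three smooth weights, is supported in
$\nu\asymp xy$ and satisfies
$\partial_d^i\partial_\nu^jW\ll_{i,j}Z^{-i}(xy)^{-j}$.

Put $g=(d,Q)$, $d=gd'$ and $Q=gQ'$. In a nonzero term, $g$ is prime to $M$
and divides $\nu_1$. It therefore divides both $d_1$ and $b_1-b_2$. For
fixed $g$, the congruence reads $l\equiv(\nu_1/g)\overline{d'}\pmod{Q'}$,
where $(d',Q')=1$ and the bar denotes an inverse. By Poisson summation, the
sum over $l$ equals
\[
\sum_{j\in\ZZ}W_j(d)\,\ee\Bigl(\frac{j(\nu_1/g)\overline{d'}}{Q'}\Bigr),
\qquad
W_j(d)=\frac1{dQ'}\int W(d,\nu)\,\ee\Bigl(-\frac{j\nu}{dQ'}\Bigr)\,d\nu .
\]
Put $\lambda=xy/(ZQ')\asymp gx/Z^2$. Integration by parts shows that the
supremum and the total variation of $W_j$ on $[Z,2Z]$ are
$O(\lambda(1+\lambda|j|)^{-2})$.

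For $j=0$, the partial sums of $\chi(d')$ over $(d',Q')=1$ are
$O(x^\varepsilon)$, by M\"obius inversion. Partial summation gives the bound
$O(x^{1+\varepsilon}g/Z^2)$. Summing over $g\mid b_1-b_2$ and over the
multiples $d_1\le2Z$ of $g$, we obtain $O(x^{1+\varepsilon}/Z)$.

For $j\ne0$, note that $d'$ runs through an interval of length at most $Q'$.
Split it into classes modulo $M$ and complete to Kloosterman sums of
modulus $MQ'$. Weil's bound \cite[Chapter~11]{IK04} gives, for any
subinterval $I$,
\[
\sum_{d'\in I,\ (d',Q')=1}\chi(d')\,
\ee\Bigl(\frac{j(\nu_1/g)\overline{d'}}{Q'}\Bigr)
\ll x^\varepsilon Q^{1/2}(j\nu_1,Q)^{1/2}
\ll x^\varepsilon yZ^{1/2}(j,Q)^{1/2}.
\]
Moreover,
\[
\sum_{j\ne0}\lambda(1+\lambda|j|)^{-2}(j,Q)^{1/2}
\ll\sum_{l\mid Q}l^{-1/2}\ll x^\varepsilon.
\]
After summation over $g$ and $d_1$, the nonzero frequencies contribute
\[
\ll x^\varepsilon yZ^{3/2}\ll x^{3/4+\varepsilon}y^{7/4}
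\ll x^{1+\varepsilon}/R,
\]
because $y\le x^{1/16}$. Thus $\mathcal T(b_1,b_2)\ll x^{1+\varepsilon}/R$,
and \eqref{eq:cauchy} gives $E_Z^2\ll x^{2+\varepsilon}(y+y^2/R)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shifted}]
Sum \eqref{eq:hyperbola} over $A\times B$. For $d\le R$ the weight $V$
equals $1$, and Lemma~\ref{lem:small} applies. By Lemma~\ref{lem:large} and
\eqref{eq:dense}, the $O(\log x)$ dyadic ranges with $d>R$ contribute
$o(|A||B|)$. Since $L(1,\chi)>0$, the total is positive.
\end{proof}

\section{Integral points on the tangent sections}\label{sec:surfaces}

\begin{thm}\label{thm:surfaces}
There is an absolute constant $J_0$ with the following property. Let
$J\ge J_0$, and let $Y_1,\ldots,Y_J$ be admissible surfaces with distinct
fields $K_j$. For each $j$, let $\Sigma_j$ consist of the primes up to $J$
and at most $J$ further primes, and suppose that it contains the
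exceptional primes of $Y_j$. Let
$\Omega_j\subset\prod_{p\in\Sigma_j}Y_j(\QQ_p)$ be open and nonempty. Then,
for some $j$, there is a point $(t,u,v)\in Y_j(\QQ)\cap\Omega_j$ which is
integral outside $\Sigma_j$.
\end{thm}

We first attach a modulus, a residue class and a unit to each surface. In
the next two subsections the index $j$ is omitted, and we write $z=(u,v)$.

\subsection{The local conditions}

Choose a point $(t_p,z_p)_{p\in\Sigma}$ of $\Omega$ at which $q$ and
$\Nm(\xi)$ do not vanish. Multiply $\xi$ by a suitable product of primes in
$\Sigma$, and $\kappa,\alpha$ by its square. We may then assume in
\eqref{eq:norm} that $\kappa,\alpha\in\ZZ$ and $\xi(z_p)\in\OO_p$. Put
\[
m'=\pm\prod_{p\in\Sigma}p^{v_p(q(z_p))},
\]
with the sign chosen so that $\kappa\alpha m'>0$.

The field $\QQ(\theta)$ has no nontrivial abelian subfield. Chebotarev's
theorem therefore gives a large prime $\ell_0\notin\Sigma$, with a place of
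degree one in $\QQ(\theta)$, which is as close as we wish to $q(z_p)/m'$
for all $p\in\Sigma$. Put $m=m'\ell_0$. Since $dq\ne0$ at $z_p$, we can
move the points $z_p$ slightly so that $q(z_p)=m$. By Hensel's lemma, the
reduction of $\theta$ lifts to $z_{\ell_0}\in\ZZ_{\ell_0}^2$ with
$q(z_{\ell_0})=m$. There $\ell_0\mid c$, so $t=-c/q$ is integral.

Put $\Sigma'=\Sigma\cup\{\ell_0\}$, $\xi_p=\xi(z_p)$ and $k=\kappa m$. Since
$k=\Nm(\xi_p)-\alpha$ for $p\in\Sigma'$, the number $k$ is an integer. Both
$k$ and $\alpha$ have all their prime factors in $\Sigma'$, and
\begin{equation}\label{eq:sign}
k\alpha>0.
\end{equation}
Choose positive integers $M_0\mid M_1$, divisible by $8\disc K$ and with
set of prime factors exactly $\Sigma'$, such that:
\begin{enumerate}
\item if $\xi(z)\in\xi_p(1+M_0\OO_p)$ for all $p\in\Sigma'$, then
$q(z)\ne0$, and the point $(-c(z)/q(z),z)$ lies in $\Omega$ and is integral
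at $\ell_0$;
\item if $s\equiv1\pmod{M_1}$, then $ks+\alpha$ is the norm of an element
of $\xi_p(1+M_0\OO_p)$ for every $p\in\Sigma'$.
\end{enumerate}
The second condition can be met because the norm is an open map on
$\OO_p^\times$. Finally, fix a unit $\epsilon\equiv1\pmod{M_0}$ of $K$, of
norm one and infinite order.

\subsection{Auxiliary primes}

Let $T$ be the torus of elements of norm one in $K$, let $\mathbb A_f$ be
the ring of finite ad\`eles of $\QQ$, and put
\[
\mathcal U=\Bigl\{\tau\in\prod_p\OO_p^\times:
\Nm(\tau)=1,\ \tau\equiv1\bmod M_0\Bigr\},\qquad
\mathcal C=T(\mathbb A_f)/T(\QQ)\,\mathcal U .
\]
By Hilbert's Theorem 90, the map $\lambda\mapsto\lambda/\overline\lambda$
on finite id\`eles makes $\mathcal C$ a quotient of the ray class group of
$K$ modulo $M_0$. For each $\gamma\in\mathcal C$, choose a split prime
$r_\gamma$ and a prime ideal $\mathfrak r_\gamma$ above it with image
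$\gamma$. Using narrow ray classes, choose also two split primes $r_1,r_2$
and $\eta_1,\eta_2\in\OO_K$ with
\[
\eta_i\equiv1\pmod{M_0},\qquad \Nm(\eta_i)=-r_i,
\]
and put $\mathfrak r_i=(\eta_i)$. Let $\mathcal R$ be the set of all these
rational primes. We take them distinct, outside $\Sigma'$, and so large
that $\sum_{r\in\mathcal R}1/r\le1$.

Put $M=M_1\prod_{r\in\mathcal R}r^2$, and define $m_0\in(\ZZ/M)^\times$ by
\begin{equation}\label{eq:m0}
m_0\equiv1\pmod{M_1},\qquad
km_0+\alpha\equiv r\pmod{r^2}\quad(r\in\mathcal R).
\end{equation}
The hypothesis on $\Sigma$ gives
\begin{equation}\label{eq:rho}
M/\varphi(M)\ll\log J.
\end{equation}
As $-r_i\equiv1\pmod{M_0}$, quadratic reciprocity shows that every prime in
$\Sigma'$ is a square modulo $r_i$, whereas $-1$ is not. Since
$m_0\equiv-\alpha/k\pmod{r_i}$, the choice of sign \eqref{eq:sign} yields
\begin{equation}\label{eq:nonresidue}
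\Bigl(\frac{m_0}{r_1}\Bigr)=\Bigl(\frac{m_0}{r_2}\Bigr)=-1.
\end{equation}

We apply the terminology of Lemma~\ref{lem:sieve} with $L=K(\theta)$.

\begin{lem}\label{lem:classes}
There are $\gg\varphi(M)/\log J$ classes $a$ modulo $M$ such that $a$ and
$m_0/a$ are allowed and
\begin{equation}\label{eq:symbols}
\Bigl(\frac a{r_1}\Bigr)=-1,\qquad\Bigl(\frac a{r_2}\Bigr)=1.
\end{equation}
\end{lem}

\begin{proof}
Modulo $M_1$ we have $m_0/a=a^{-1}$, so the conditions on the two classes
agree there. Require $a\equiv7\pmod8$ and $a\not\equiv1\pmod\ell$ for all
odd $\ell\mid M_1$. By \eqref{eq:rho}, this leaves a proportion
$\gg1/\log J$ of the classes. If no prime $\ell\ge5$ ramifies in $K$, then
$a\equiv-1\pmod{24}$ gives $\chi(a)=\chi(-1)=1$. Otherwise, once the other
components of $a$ are chosen, the condition $\chi(a)=1$ prescribes the
Legendre symbol of $a$ at such a prime $\ell$. This keeps at least a third
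of the classes. At each $r\in\mathcal R$ we must exclude the residues $1$
and $m_0$, and at $r_1,r_2$ we impose \eqref{eq:symbols}. Since
$\sum1/r\le1$, these conditions cost only an absolute constant factor.
\end{proof}

\subsection{Construction of the point}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Make the preceding choices for all $J$ surfaces. Then take $x$ large and
put $y=x^{\delta/2}$.

\smallskip\noindent\emph{Choice of the surface.}
Apply Lemma~\ref{lem:units} at $x$ and at $y$. There is an index $j$ with
\[
|\mathcal E_j(x)|\ll\frac{x}{J(\log x)^2},\qquad
|\mathcal E_j(y)|\ll\frac{y}{J(\log y)^2}.
\]
Fix this index and again omit it. Remove $\mathcal E_j(x)$ and
$\mathcal E_j(y)$ from the sets of primes given by Lemma~\ref{lem:sieve} at
$x$ and $y$. With $O(\varphi(M)/J)$ exceptions, each allowed class retains
as many primes as are required in \eqref{eq:dense}. If $J_0$ is large
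enough, Lemma~\ref{lem:classes} supplies a class $a$ for which neither $a$
nor $m_0/a$ is an exception. Let $A\subset\mathcal P(x)$ and
$B\subset\mathcal P(y)$ be the remaining primes in these two classes.

\smallskip\noindent\emph{Choice of the primes.}
For $(p_1,p_2)\in A\times B$, put $\nu=kp_1p_2+\alpha$. By \eqref{eq:m0}
and the choice of $M_1$, at each prime dividing $M$ the number $\nu$ is a
local norm from $K$, with valuation independent of $p_1,p_2$. Write
$|\nu|=n_0n$, where $n$ is the part prime to $M$. Then $n_0$ is fixed.
Since $K$ is real, the product formula for the Hilbert symbol gives
$\chi(n)=1$.

In view of \eqref{eq:sign} and \eqref{eq:rho},
Proposition~\ref{prop:shifted} applies with $|k|$ and $|\alpha|$ in place
of $k$ and $h$. We obtain $p_1,p_2$ for which $n$ is the norm of an ideal
of $\OO_K$.

\smallskip\noindent\emph{Solving the norm equation.}
For every prime $p$ there is now $\xi'_p\in\OO_p$ of norm $\nu$. We take
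$\xi'_p\in\xi_p(1+M_0\OO_p)$ for $p\in\Sigma'$. For $r\in\mathcal R$, with
chosen ideal $\mathfrak r$, we take $\xi'_r$ to generate
$\overline{\mathfrak r}\OO_r$. By the Hasse norm theorem, $\nu=\Nm(\xi^0)$
for some $\xi^0\in K$.

Let $\gamma^{-1}$ be the class of $(\xi'_p/\xi^0)_p$ in $\mathcal C$, and
let $\pi$ generate $\mathfrak r_\gamma\OO_{r_\gamma}$. Multiplying
$\xi'_{r_\gamma}$ by $\pi/\overline\pi$ keeps it integral and makes the
class trivial. Hence there is $\xi^1\in\OO_K$, divisible by
$\overline{\eta_1\eta_2}$, such that
\begin{equation}\label{eq:solution}
\Nm(\xi^1)=\nu,\qquad\xi^1\in\xi_p(1+M_0\OO_p)\quad(p\in\Sigma').
\end{equation}
Put $\beta_i=\eta_i/\overline{\eta_i}$. The element $\xi^1$ remains
integral, and still satisfies \eqref{eq:solution}, after multiplication by
any of
\begin{equation}\label{eq:multipliers}
\epsilon^{2e}\beta_1^{e_1}\beta_2^{e_2},\qquad
e\in\ZZ,\quad e_1,e_2\in\{0,1\}.
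\end{equation}

\smallskip\noindent\emph{The divisibility condition.}
Both $p_1$ and $p_2$ split in $K$. Choosing a prime above each, we identify
\[
T(\FF_{p_1})\times T(\FF_{p_2})=\FF_{p_1}^\times\times\FF_{p_2}^\times.
\]
By the choice of $A$ and $B$, the unit $\epsilon^2$ has order $(p_i-1)/2$
in the $i$th factor. These orders are coprime, because $p_2<x^\delta$. Thus
$\epsilon^2$ generates the subgroup of squares in the product.

For $p=p_1,p_2$, the quadratic character of
$\beta_i=-r_i/\overline{\eta_i}^{\,2}$ is
$\bigl(\frac{-r_i}p\bigr)=\bigl(\frac p{r_i}\bigr)$. By
\eqref{eq:nonresidue} and \eqref{eq:symbols}, the pairs of characters of
$\beta_1$ and $\beta_2$ are $(-1,1)$ and $(1,-1)$. The elements
\eqref{eq:multipliers} therefore cover all of
$T(\FF_{p_1})\times T(\FF_{p_2})$.

The group $T(\FF_{p_i})$ acts transitively on the $\FF_{p_i}$-points of
$\Nm(\xi)=\alpha$, which is the conic $q=0$. These points include the
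reductions of $\xi^1$ and of $\theta$. After multiplication by a suitable
element \eqref{eq:multipliers}, the point $z\in\QQ^2$ with $\xi(z)=\xi^1$
thus satisfies $c(z)\equiv0$ modulo $p_1$ and modulo $p_2$. It is integral
outside $\Sigma$, and $q(z)=mp_1p_2$ by \eqref{eq:norm}. Hence
$t=-c(z)/q(z)$ is integral outside $\Sigma'$. By the choice of $M_0$, the
point $(t,z)$ is integral at $\ell_0$ and lies in $\Omega$.
\end{proof}

\section{Integral points on the threefold}\label{sec:threefold}

\begin{thm}\label{thm:closure}
Let $f$ be general, let $P\in D(\QQ)\cap D(\RR)^0$, and let $S$ be a finite
set of primes containing the bad ones. For $p\in S$, let
$\bx_p\in\ZZ_p^4$ be a smooth point of $Y_P$. Then $f$ has integer zeros
arbitrarily close to $\bx_p$ for all $p\in S$.
\end{thm}

\begin{proof}
Let $O_p\subset\ZZ_p^4$ be an open neighbourhood of $\bx_p$. By the
implicit function theorem, $Y_{P'}(\QQ_p)$ meets $O_p$ for all $p\in S$
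whenever $P'$ lies in a small open neighbourhood $W$ of $P$ in
$\prod_{p\in S}D(\QQ_p)$. By Lemma~\ref{lem:open}, the set $W$ contains a
hyperbolic rational point. Let $P_1,\ldots,P_J\in W$ be given by
Proposition~\ref{prop:many}.

Let $\Sigma_j$ consist of the primes up to $J$ and the primes in part (2)
of that proposition. For large $J$, this set contains $S$ and satisfies the
hypothesis of Theorem~\ref{thm:surfaces}. Define $\Omega_j$ by the
conditions $\bx\in O_p$ for $p\in S$ and $\bx\in\ZZ_p^4$ for
$p\in\Sigma_j\setminus S$. It is nonempty by Lemma~\ref{lem:local}. Under
\eqref{eq:coordinates}, the point given by Theorem~\ref{thm:surfaces}
becomes an integer zero of $f$ lying in every $O_p$.
\end{proof}

This proves the first assertion of Theorem~\ref{thm:main}. For the others,
we show that at large primes most local points lie on a tangent section.

\begin{lem}\label{lem:covering}
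Let $\Psi:\Aff^2\dashrightarrow D$ be dominant and defined over $\QQ$.
There is $g\in\ZZ[\bx]$, not identically zero on $U$, with the following
property. If $\bx\in\ZZ_p^4$ is a zero of $f$ and $p\nmid g(\bx)$, then
$\bx$ is a smooth point of $Y_{\Psi(z)}$ for some $z\in\QQ_p^2$ at which
$\Psi$ is defined.
\end{lem}

\begin{proof}
Choose a reduced curve $B\subset D$ such that $\Psi$ restricts to a finite
\'etale morphism $V\to D\setminus B$, with $V\subset\Aff^2$ open. For
$\bx\in\Aff^4$, put $C_\bx=\{P\in D:\ell_P(\bx)=0\}$. These divisors belong
to the base-point-free linear system given by the restriction to $D$ of the
Gauss map $\gamma$ of $X$, which is finite.

Let $\mathcal V\subset\CC^4$ be the Zariski open set where $C_\bx$ is a
smooth curve meeting $B$ transversally at smooth points of $B$. By
Bertini's theorems, $\mathcal V$ is nonempty and the inverse image of a
general $C_\bx$ in $V$ is connected. These inverse images form a
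topological fibre bundle over $\mathcal V$, so they are connected for all
$\bx\in\mathcal V$.

We claim that $U$ meets $\mathcal V$. Suppose not. Then one can find an
analytic open subset of $U(\CC)$ and a holomorphic map $\bx\mapsto P(\bx)$
from it to a stratum $\Theta$, such that the restriction of
$P\mapsto\ell_P(\bx)$ to $\Theta$ vanishes at $P(\bx)$ together with its
differential. Here $\Theta$ is $D$, the smooth locus of $B$, or a singular
point of $B$. Differentiating $\ell_{P(\bx)}(\bx)=0$ shows that
$H_{P(\bx)}$ is tangent to $U$ at $\bx$. Hence
$\gamma(X)\subset\gamma(D)$, contrary to the finiteness of $\gamma$.

A general $\bx\in U$ also satisfies $\gamma(\bx)\notin\gamma(D)$, so it is
a smooth point of each tangent section containing it. Consider the variety
of pairs $(z,\bx)\in V\times U$ such that $\bx$ is a smooth point of
$Y_{\Psi(z)}$. Over a dense open subset of $U$, it is a smooth family of
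geometrically irreducible curves. Spread this family out over the locus
$g\ne0$ of the integral model, taking $g$ divisible by all small primes.
The Lang--Weil estimate and Hensel's lemma complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approximation}]
Take $\Psi$ with $\Psi(0)=P$ from Lemma~\ref{lem:parametrization}. Take $g$
from Lemma~\ref{lem:covering}, and multiply it by the product of the bad
primes. Consider a solution modulo $n$ at which $g$ is invertible. No prime
$p\mid n$ is bad, so the solution lifts to a zero $\bx_p\in\ZZ_p^4$ of $f$.
This is a smooth point of some $Y_{\Psi(z_p)}$.

Choose $z\in\QQ^2$ close to $z_p$ for $p\mid n$, and close to $0$ at the bad
primes and the real place. Then $\Psi(z)\in D(\RR)^0$. By the implicit
function theorem, $Y_{\Psi(z)}$ has smooth integral points at the bad
primes, and smooth points close to $\bx_p$ for $p\mid n$. Apply
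Theorem~\ref{thm:closure} to $\Psi(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A thin set lies in the union of a proper closed subset $Z\subset U$ and the
images of the rational points of finitely many geometrically irreducible
covers of degree at least two. Fix one such cover. By
\cite[\S3.6]{Ser08}, there are infinitely many primes $p$ modulo which the
integer points in its image miss a fixed positive proportion of the zeros
of $f$. For large $p$, one of the missed zeros lies outside $Z$ and has
$g\ne0$. Choose such a zero for each cover, using distinct primes, and one
further zero outside $Z\cup\{g=0\}$ modulo another prime.
Theorem~\ref{thm:approximation} gives an integer solution with all these
reductions, and it lies outside the thin set. In particular, the integer
solutions are Zariski dense.
\end{proof}

\section{Consequences and examples}\label{sec:consequences}

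\subsection{A fixed cubic part}

\begin{proof}[Proof of Theorem~\ref{thm:leading}]
Take $P=(1,0,0,0)$. The hyperplane $H_P$ is $x_2=-G_2(P)$. With
$(t,u,v)=(x_1,x_3,x_4)$, the polynomials $q$ and $c$ are integral, and $q$
has quadratic part $Q(0,u,v)$. Thus $P$ is hyperbolic. It lies on
$D(\RR)^0$, since a second component of $D(\RR)$ bounds a convex set.

For odd $p$, the reduction of $q$ is a nonzero polynomial of degree less
than $p$, so it takes a nonzero value on $\FF_p^2$. The same conclusion
holds for $p=2$, because the coefficient of $uv$ is odd. Solving
\eqref{eq:Y} for $t$ gives a smooth point of $Y_P$ in $\ZZ_p^4$ for every
$p$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{example}
Let $Q=x_3^2+x_3x_4-x_4^2$, of discriminant $5$, and let
\[
F=x_1^2x_2+x_1Q+x_2^3+x_3^3 .
\]
A singular point of $F$ would satisfy
\[
2x_1x_2+Q=0,\quad x_1^2+3x_2^2=0,\quad
x_1(2x_3+x_4)+3x_3^2=0,\quad x_1(x_3-2x_4)=0.
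\]
If $x_1=0$, all coordinates vanish. If $x_1=1$, the last two equations make
$x_3$ and $x_4$ rational, and the first then makes $x_2$ rational, which
contradicts the second. Hence $F$ is nonsingular. By
Lemma~\ref{lem:general} and Theorem~\ref{thm:leading}, the equation
$F+G=0$ has a Zariski dense set of integer solutions for every integral
quadratic polynomial $G$ outside a fixed hypersurface in $\Aff^{15}$.
\end{example}

\subsection{Bounded denominators}

\begin{proof}[Proof of Theorem~\ref{thm:denominators}]
Suppose that the given rational point lies on the convex component of
$D(\RR)$. Lemma~\ref{lem:open} then gives a transversal pair of rational
points on that component, and their third point lies on $D(\RR)^0$. In all
cases, the same lemma now provides a hyperbolic point
$P\in D(\QQ)\cap D(\RR)^0$. Since $q\ne0$, the surface $Y_P$ has a smooth
$\QQ_p$-point for each bad prime $p$. Let $N$ be a product of powers of bad
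primes which clears the denominators of these points. The polynomial
$N^3f(\bx/N)$ is integral and general, and has no new bad primes. Apply
Theorem~\ref{thm:main} to it.
\end{proof}

\begin{rmk}\label{rmk:limits}
The local hypothesis of Theorem~\ref{thm:main} does not follow from
$p$-adic solubility. Suppose that
\[
f\equiv x_1^3+x_2^3+x_3^3+x_4^3-4\pmod{27}.
\]
Then $f$ has a zero in $\ZZ_3^4$ by Hensel's lemma, and every such zero has
all $x_i\equiv1\pmod3$. If it lay on $H_P$ with $P$ primitive, we would
have $\sum P_i^2\equiv0\pmod3$. Exactly three of the $P_i$ would be prime
to $3$, so $\sum P_i^3\not\equiv0\pmod9$, a contradiction. Our theorems say
nothing about the integer zeros of such polynomials. They also exclude the
polynomials $F-n$, for which the conic $q=0$ is always singular.
\end{rmk}

\begin{thebibliography}{BHB09}

\bibitem[BHB09]{BHB09} T.~D. Browning and D.~R. Heath-Brown,
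\emph{Integral points on cubic hypersurfaces}, in: Analytic Number Theory,
Cambridge Univ. Press, 2009, 75--90.

\bibitem[BZ26]{BZ26} T.~Browning and A.~Zanoli,
\emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem[CG72]{CG72} C.~H. Clemens and P.~A. Griffiths,
\emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math.
\textbf{95} (1972), 281--356.

\bibitem[Coc19]{Coc19} S.~Coccia,
\emph{The Hilbert Property for integral points of affine smooth cubic
surfaces}, J. Number Theory \textbf{200} (2019), 353--379.

\bibitem[Coh06]{Coh06} J.~Cohen,
\emph{Primitive roots in quadratic fields}, Int. J. Number Theory
\textbf{2} (2006), 7--23.

\bibitem[CW75]{CW75} G.~Cooke and P.~J. Weinberger,
\emph{On the construction of division chains in algebraic number rings,
with applications to $\mathrm{SL}_2$}, Comm. Algebra \textbf{3} (1975),
481--524.

\bibitem[CZ17]{CZ17} P.~Corvaja and U.~Zannier,
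\emph{On the Hilbert property and the fundamental group of algebraic
varieties}, Math. Z. \textbf{286} (2017), 579--602.

\bibitem[CZ26]{CZ26} P.~Corvaja and U.~Zannier,
\emph{Rational and integral values of rational functions at rational
points}, with an appendix by D.~Masser, arXiv:2608.28255.

\bibitem[CZu22]{CZu22} P.~Corvaja and F.~Zucconi,
\emph{On integral points of some Fano threefolds and their Hilbert schemes
of lines and conics}, arXiv:2211.03397.

\bibitem[DL64]{DL64} H.~Davenport and D.~J. Lewis,
\emph{Non-homogeneous cubic equations}, J. London Math. Soc. \textbf{39}
(1964), 657--671.

\bibitem[Dem66]{Dem66} V.~A. Dem'janenko,
\emph{Sums of four cubes}, Izv. Vyssh. Uchebn. Zaved. Mat. (1966), no.~5,
64--69.

\bibitem[Dra17]{Dra17} S.~Drappeau,
\emph{Sums of Kloosterman sums in arithmetic progressions, and the error
term in the dispersion method}, Proc. London Math. Soc. \textbf{114}
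(2017), 684--732.

\bibitem[DZ94]{DZ94} R.~Dvornicich and U.~Zannier,
\emph{Fields containing values of algebraic functions}, Ann. Scuola Norm.
Sup. Pisa \textbf{21} (1994), 421--443.

\bibitem[GS22]{GS22} A.~Ghosh and P.~Sarnak,
\emph{Integral points on Markoff type cubic surfaces}, Invent. Math.
\textbf{229} (2022), 689--749.

\bibitem[GM84]{GM84} R.~Gupta and M.~R. Murty,
\emph{A remark on Artin's conjecture}, Invent. Math. \textbf{78} (1984),
127--130.

\bibitem[HT08]{HT08} B.~Hassett and Y.~Tschinkel,
\emph{Log Fano varieties over function fields of curves}, Invent. Math.
\textbf{173} (2008), 7--21.

\bibitem[HB86]{HB86} D.~R. Heath-Brown,
\emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford
\textbf{37} (1986), 27--38.

\bibitem[IK04]{IK04} H.~Iwaniec and E.~Kowalski,
\emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[Kol02]{Kol02} J.~Koll\'ar,
\emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu
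\textbf{1} (2002), 467--476.

\bibitem[KL24]{KL24} J.~Koll\'ar and J.~Li,
\emph{The Mordell--Schinzel conjecture for cubic diophantine equations},
arXiv:2412.12080.

\bibitem[Lin63]{Lin63} Yu.~V. Linnik,
\emph{The Dispersion Method in Binary Additive Problems}, Amer. Math. Soc.,
1963.

\bibitem[Mon68]{Mon68} H.~L. Montgomery,
\emph{A note on the large sieve}, J. London Math. Soc. \textbf{43} (1968),
93--98.

\bibitem[MM87]{MM87} M.~R. Murty and V.~K. Murty,
\emph{A variant of the Bombieri--Vinogradov theorem}, in: Number Theory
(Montreal, 1985), CMS Conf. Proc. \textbf{7}, 1987, 243--272.

\bibitem[MP13]{MP13} M.~R. Murty and K.~L. Petersen,
\emph{A Bombieri--Vinogradov theorem for all number fields}, Trans. Amer.
Math. Soc. \textbf{365} (2013), 4987--5032.

\bibitem[Ser08]{Ser08} J.-P. Serre,
\emph{Topics in Galois Theory}, 2nd ed., A~K Peters, 2008.

\bibitem[SD01]{SD01} P.~Swinnerton-Dyer,
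\emph{Weak approximation and $R$-equivalence on cubic surfaces}, in:
Rational Points on Algebraic Varieties, Progr. Math. \textbf{199},
Birkh\"auser, 2001, 357--404.

\end{thebibliography}

\end{document}
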